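\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\H}{\operatorname{H}}
\newcommand{\fBr}{\widehat{\mathrm{Br}}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\gr}{\operatorname{gr}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
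\newcommand{\syn}{\mathrm{syn}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\tp}{\mathrm{top}}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem*{exam*}{Example}

\title{\bf K3 spectra on the whole moduli stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
It is shown that the structure sheaf of the moduli stack of polarised K3 surfaces of degree~$2d$ over~$\ZZ[1/2d]$ lifts to a sheaf of even periodic $E_\infty$ ring spectra whose formal groups are the formal Brauer groups. The sheaf is defined integrally, and it extends across the supersingular locus, where Landweber exactness fails.
\end{abstract}

\section{Introduction}

Elliptic curves contribute to stable homotopy theory on two levels. On the first, Landweber's theorem turns each sufficiently general family of curves into a cohomology theory. On the second, the theorem of Goerss, Hopkins and Miller organises these theories into a sheaf of $E_\infty$ ring spectra on the moduli stack, see~\cite{Behrens} and~\cite{Ell2}. It takes the second level to produce~$\mathrm{TMF}$, the spectrum of global sections.

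For K3 surfaces, the formal Brauer group of Artin and Mazur~\cite{AM} takes the place of the formal group of a curve. The first level was reached by Szymik~\cite{Szymik1}, who credits the idea to Hopkins and Morava. He defined K3 spectra and constructed them, as ring spectra up to homotopy, over the local rings of the moduli stack at the points of finite height. In~\cite{Szymik2} he found $E_\infty$ structures over the deformation rings of ordinary surfaces. The second level has been put forward as a problem in~\cite{Szymik2},~\cite{Nogami} and~\cite{Propp}.

There are two obstacles. Lurie's realisation theorem~\cite{Ell2},~\cite{Davies}, on which topological automorphic forms~\cite{BL} rest, needs the deformations to be governed by a one-dimensional $p$-divisible group. For a K3 surface of finite height~$h$, the enlarged formal Brauer group misses $h-1$ of the parameters, see~\cite{NO}. The more serious obstacle is the supersingular locus. There the height is infinite, Landweber's theorem does not apply, and the spectra cannot be glued from $K(n)$-local pieces.

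This text solves the problem on the whole moduli stack~$\M_{2d}$ over~$\ZZ[1/2d]$, for every~$d$. The main result, Theorem~\ref{thm:main}, provides an \'etale sheaf of $E_\infty$ ring spectra on~$\M_{2d}$ whose value on each affine chart is a K3 spectrum for the universal family. Supersingular surfaces are included, and nothing is completed.

The way across the supersingular locus is to add variables. The $p$-adic deformations of a polarised K3 surface are those of a piece of orthogonal linear algebra of rank~$21$, and the same linear algebra makes sense in every rank~$N$. The locus of infinite height has codimension about~$N/2$. Once spectra have been constructed at all finite heights, a Hartogs argument therefore extends their Postnikov sections across that locus, in a range which grows with~$N$. The moduli of rank~$21$ are a transverse intersection of divisors in the moduli of rank~$N$, and these divisors are moduli of rank~$N-1$. A relative smash product brings the extension back to rank~$21$, and one lets~$N$ tend to infinity. The embedding is borrowed from the theory of Borcherds products, see~\cite{HMP}. The chromatic and arithmetic gluing follows the pattern of~\cite{Behrens}.

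Section~2 sets up the linear algebra, using the work of Gardner and Madapusi~\cite{GM}, and Section~3 lifts it to ring spectra. Section~4 treats finite heights in all ranks at once, and Section~5 crosses the locus of infinite height. The main theorem and some examples are in Section~6. No uniqueness statement is made.

\section{K3 gauges}

This section replaces K3 surfaces by linear algebra which controls their deformations. An odd prime~$p$ is fixed until the end of Section~5.

\subsection{Gauges}

A ring is called {\it admissible} if it is $p$-complete, $p$-torsion free and quasisyntomic. A {\it cover} is a quasisyntomic cover. Tensor products of $p$-complete objects are completed, and $\Spf$ refers to the $p$-adic topology.

A {\it gauge} over a $p$-complete ring~$R$ is a vector bundle on the syntomification~$R^\syn$ of Drinfeld and Bhatt--Lurie, see~\cite{Bhatt}. A gauge of {\it level~$n$} is a vector bundle on $R^\syn\otimes\ZZ/p^n$. For admissible rings and for perfect fields these stacks are classical. Gauges satisfy descent along covers. The restriction of a gauge~$M$ to the Hodge point $\Spf(R)\times\B\GG_m$ is a graded projective module~$\bigoplus\gr_iM$. The degrees which occur are the {\it weights}, normalised so that $\O\{1\}$ has weight~$1$. The following facts will be used.

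\begin{itemize}
\item[(G1)] There is an exact equivalence $G\mapsto M(G)$ between $p$-divisible groups and gauges with weights in~$\{0,1\}$, and likewise at level~$n$, such that
$G[p^n](A)=\H^0(A^\syn,M(G)/p^n)$.
The rank of~$M(G)$ is the height of~$G$, one has $\gr_1M(G)=\Lie(G)$, and the \'etale realisation of~$M(G)$ is the Tate module. See~\cite[Theorems~A and~C]{GM} and~\cite[Theorems~A and~B]{MM}.

\item[(G2)] Over an algebraically closed field of characteristic~$p$, the cohomology of a gauge of level one with weights~$\leqslant0$ is the fibre of $1-F$, where~$F$ is the Frobenius of the underlying vector space, see~\cite[Chapter~4]{Bhatt}. Hence $\H^1=0$, and $\H^0=0$ if~$F$ is nilpotent. On $M(G)^\vee/p$, it is nilpotent if~$G$ is connected.

\item[(G3)] Let~$H$ be a smooth affine group over~$\ZZ_p$, and~$\mu$ a cocharacter with weights~$\leqslant1$ on the Lie algebra. The $H$-torsors of type~$\mu$ on $R^\syn\otimes\ZZ/p^n$ form a smooth quasi-compact $p$-adic formal Artin stack with affine diagonal. The maps which lower~$n$ are smooth and surjective. Lifts of a torsor along a square-zero extension correspond to lifts of its Hodge filtration. Thus the tangent complex is $\gr_1\mathfrak h\otimes^{\mathbb L}\ZZ/p^n$ at level~$n$ and $\gr_1\mathfrak h$ in the limit, where~$\mathfrak h$ is the adjoint gauge. For reductive~$H$, the special fibre at level one is a gerbe over the stack of $H$-zips. See~\cite[Theorems~D,~E and~G]{GM}.
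\end{itemize}

By~\cite{BHL}, the points of these stacks over an $I$-adically complete noetherian ring~$R$, with $p\in I$, are the compatible families of points over the~$R/I^k$.

\subsection{Definition of K3 gauges}

Let~$V$ be a unimodular symmetric $\ZZ_p$-lattice of rank~$N\geqslant3$. Such lattices are classified by rank and discriminant. If~$V$ is the orthogonal sum of~$h$ hyperbolic planes and another lattice, the latter is denoted by~$\Lambda_h$. It exists at least for $h\leqslant N/2-1$.

\begin{defi*}
A {\it K3 gauge} is a gauge~$L$ of rank~$N$ with weights $(1,0,\dots,0,-1)$, together with a perfect symmetric form whose determinant is \'etale locally that of~$V$. A {\it Brauer subgauge} is an isotropic subbundle~$M\subset L$ with weights~$(1,0,\dots,0)$. The same terms apply at level~$n$.
\end{defi*}

Write $\omega=(\gr_1L)^{-1}$. A Brauer subgauge of rank~$h$ is~$M(G)$ for a $p$-divisible group~$G$ of dimension one and height~$h$, with $\Lie(G)=\omega^{-1}$. The gauge $\bigwedge^2M(G)$ again has weights in~$\{0,1\}$. It defines a $p$-divisible group~$\bigwedge^2G$ of height~$\binom h2$ and dimension~$h-1$.

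\begin{lemm}\label{lem:split}
If~$M\subset L$ is a Brauer subgauge of rank~$h$ over an admissible ring, then $L\cong M\oplus\Lambda_h\oplus M^\vee$ over a cover.
\end{lemm}

\begin{proof}
The quotient $M^\perp/M$ has weight zero, so it is a $\ZZ_p$-local system. Its rank and discriminant show that it is~$\Lambda_h$ over a pro-\'etale cover. By~(G1), the gauge~$M^\perp$ then corresponds to an extension of $\Lambda_h\otimes\QQ_p/\ZZ_p$ by~$G$. The splittings form a torsor under a power of $\lim G[p^n]$, and this is a cover. Given a splitting,~$M$ is Lagrangian in the orthogonal complement of~$\Lambda_h$. Its Lagrangian complements are the splittings of an extension of~$\O$ by~$\bigwedge^2M$, to which the same argument applies.
\end{proof}

Let~$\cK$ be the stack of K3 gauges. For a finite non-empty set~$S$ of positive integers, let~$\cK_S$ classify K3 gauges with a flag of Brauer subgauges~$M_j$ of ranks~$j\in S$. Let~$\cB_S$ classify flags of one-dimensional $p$-divisible groups~$G_j$ of heights~$j\in S$, with \'etale quotients. For $S=\{h\}$ we write~$\cK_h$ and~$\cB_h$. A left index, as in~${}_n\cK$, indicates the level. By~(G1),
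\begin{equation}\label{eq:flag}
\cK_S=\cK_h\times_{\cB_h}\cB_S\qquad\text{for }h=\max S.
\end{equation}
Fact~(G3) applies to~$\cB_h$ with~$H=\mathrm{GL}_h$. Up to the \'etale double cover which trivialises the determinant, it applies to~$\cK$ and~$\cK_h$ with~$\mathrm{SO}(V)$ and a parabolic subgroup.

A map of $p$-complete rings will be called {\it relatively perfect} if it is $p$-completely flat and its relative Frobenius modulo~$p$ is an isomorphism.

\begin{lemm}\label{lem:etale}
{\upshape(a)} The map ${}_n\cK_h\to{}_n\cK$ is representable and \'etale.

{\upshape(b)} Let~$\cX$ be one of~$\cK$,~$\cK_h$,~$\cB_h$, and let $\Spf(R)\to\cX$ be formally \'etale, with~$R$ noetherian. Then $\Spf(R)\to{}_n\cX$ is flat. For every map $\Spf(A)\to\cX$ with~$A$ admissible, the fibre product $\Spf(A)\times_\cX\Spf(R)$ is given by a relatively perfect $A$-algebra.
\end{lemm}

\begin{proof}
(a) The two adjoint gauges differ by the tangent bundle of the isotropic Grassmannian, which is an extension
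\begin{equation}\label{eq:tangent}
0\to M^\vee\otimes(M^\perp/M)\to\mathcal T\to\textstyle\bigwedge^2M^\vee\to0.
\end{equation}
Its weights are~$\leqslant0$, so the tangent complexes agree. The map is also injective on automorphism groups.

(b) The map to~${}_n\cX$ is affine and formally smooth. Over an atlas, and modulo a power of~$p$, it is a formally smooth map of noetherian rings. Such a map is regular~\cite[$0_{\mathrm{IV}}$, 19.7.1 and~22.5.8]{EGA}, hence ind-smooth by Popescu's theorem. All its base changes are therefore flat and satisfy Cartier's theorem: modulo~$p$, the relative Frobenius is an isomorphism onto the kernel of the de Rham differential. Both properties pass to the limit over~$n$. There the differential is zero, since the map is formally \'etale.
\end{proof}

\begin{defi*}
A {\it chart} is a noetherian admissible ring~$R$, with~$R/p$ regular and $F$-finite, together with a K3 gauge~$L$ such that $\Spf(R)\to\cK$ is formally \'etale.
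\end{defi*}

By~(G3), the last condition says that the Kodaira--Spencer map
\[
(\omega\otimes\gr_0L)/p\longrightarrow\Omega^1_{R/p}
\]
is an isomorphism. As~$R/p$ is $F$-finite, this is inherited by $p$-completed localisations and by completions along ideals containing~$p$.

\subsection{Heights}\label{subsec:heights}

The {\it height} of a K3 gauge over an algebraically closed field is the least rank of a Brauer subgauge. It is infinite if there is none.

\begin{lemm}\label{lem:height}
Let~$L$ be a K3 gauge over an algebraically closed field.

{\upshape(a)} Every Brauer subgauge of~$L/p^n$ lifts to~$L$.

{\upshape(b)} A Brauer subgauge $M=M(G)$ has least rank if and only if~$G$ is connected. In that case~$M/p^n$ lies in every Brauer subgauge of~$L/p^n$.

{\upshape(c)} The gauges~$L$ and $L\perp\O$ have the same height.
\end{lemm}

\begin{proof}
The obstruction to lifting by one level lies in $\H^1(\mathcal T/p)$, with~$\mathcal T$ as in~\eqref{eq:tangent}. This vanishes by~(G2), which proves~(a). If~$G$ is connected,~(G2) and induction on~$n$ show that~$M/p^n$ has no non-zero map to a gauge of level~$n$ with weights~$\leqslant0$. This applies to the quotient by any Brauer subgauge. If~$G$ is not connected, its connected part gives a smaller Brauer subgauge. This proves~(b). The same vanishing applies to the quotient~$\O$ of $L\perp\O$, and gives~(c).
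\end{proof}

By~(a) and Lemma~\ref{lem:etale}, the height depends only on~$L/p$, and the locus of height at most~$h$ is open. Near a point of finite height there is, \'etale locally, a Brauer subgauge of level one. By~(b), the height of~$L$ is the height of the connected part of the corresponding group. The strata are therefore cut out, one after the other, by Hasse invariants. In particular, the inclusion of each stratum into the locus of finite height is an affine morphism.

\begin{lemm}\label{lem:codim}
For every chart~$R$, the locus of infinite height has codimension at least $m=\lfloor N/2\rfloor-1$ in~$\Spec(R/p)$.
\end{lemm}

\begin{proof}
By Lemma~\ref{lem:etale}(b) and~(G3), it suffices to bound the codimension in the stack of $\mathrm{SO}(V)$-zips over~$\overline\FF_p$. By~\cite{PWZ}, its points correspond to the Schubert cells of a quadric of dimension~$N-2$. The correspondence preserves codimensions, and the specialisation order refines the Bruhat order. For each $c<m$ there is thus exactly one point of codimension~$c$, and it specialises to all points of larger codimension. The locus of finite height is open. It has at least~$m$ points, since the gauges $M(G)\oplus\Lambda_h\oplus M(G)^\vee$ with~$G$ connected realise the heights $h=1,\dots,m$. So it contains all points of codimension less than~$m$.
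\end{proof}

\subsection{The gauge of a K3 surface}

Let~$\M_{2d}$ be the moduli stack of polarised K3 surfaces of degree~$2d$, a smooth Deligne--Mumford stack over~$\ZZ[1/2d]$, see~\cite{Rizov}. Assume that~$p$ does not divide~$2d$. Consider an affine scheme, \'etale over~$\M_{2d}$, over which the polarisation is given by a line bundle. Let~$R$ be the $p$-completion of its ring of functions, and $f\colon X\to\Spf(R)$ the family.

\begin{prop}\label{prop:K3}
There is a natural K3 gauge~$L$ of rank~$21$ which makes~$R$ a chart. For every Brauer subgauge~$M(G)$ of~$L$ over an admissible $R$-algebra, there is an isomorphism $G^\circ\cong\fBr_X$ of formal groups. It is compatible with base change and with inclusions of Brauer subgauges.
\end{prop}

\begin{proof}
The complex $C=\mathrm Rf^\syn_*\O$ is perfect, commutes with base change, and restricts to Hodge cohomology at the Hodge point, see~\cite{GL} and~\cite{MM}. The fibre dimensions of a perfect complex on~$R^\syn$ are maximal at the Hodge point. Hodge cohomology is locally free and lies in degrees~$0,2,4$. Hence the cohomology sheaves of~$C$ are gauges $\cH^0=\O$,~$\cH^2$ and~$\cH^4$.

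The polarisation has a Chern class~$\xi$ in~$\cH^2\{1\}$, and $\xi^2/2d$ trivialises~$\cH^4\{2\}$. The cup product is then a form on~$\cH^2\{1\}$, which is perfect by Serre duality. Let~$L$ be the orthogonal complement of~$\xi$. It has the required weights. Its discriminant is locally constant, and~$V$ is chosen accordingly on each component. By the crystalline comparison, the Kodaira--Spencer map of~$L$ measures the variation of the Hodge line in primitive de Rham cohomology. It is an isomorphism by the local Torelli theorem~\cite{Deligne}.

The complex $C\{1\}/p^n$ computes flat cohomology with coefficients in~$\mu_{p^n}$, see~\cite[Theorem~B]{MM}. The higher cohomology of~$\cH^0\{1\}/p^n$ vanishes locally in the flat topology, and $\cH^4\{1\}=\O\{-1\}$ has no cohomology. Hence $\mathrm R^2f_*\mu_{p^n}$ is the sheaf of sections of~$\cH^2\{1\}/p^n$. By~(G1) there are natural maps
\[
G[p^n]\longrightarrow\mathrm R^2f_*\mu_{p^n}\longrightarrow\mathrm R^2f_*\GG_m,
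\]
and these induce a homomorphism $G^\circ\to\fBr_X$.

Both formal groups have dimension one. It is therefore enough to check injectivity on $A=\kappa[\epsilon]$, for~$\kappa$ algebraically closed of characteristic~$p$. The group $G[p](A)$ injects into $\H^2(X_A,\mu_p)$, because~$M(G)$ is a subbundle. The kernel of the map from there to $\H^2(X_A,\GG_m)$ is $\mathrm{Pic}(X_A)/p=\mathrm{Pic}(X_\kappa)/p$. This injects into $\H^2(X_\kappa,\mu_p)$, so it contains no non-zero tangent vector.
\end{proof}

\section{Oriented gauges}

This section lifts the stacks~$\cK_S$ to ring spectra. By Lemma~\ref{lem:split}, the stack~$\cK_h$ is a classifying stack over~$\cB_h$, and Lurie has lifted~$\cB_h$. What remains is to lift the structure group, and to do so coherently in~$S$ and in the rank.

\subsection{Even periodic ring spectra}

Let~$\cA$ be the $\infty$-category of $p$-complete even periodic $E_\infty$ rings~$B$ with~$\pi_0B$ admissible. As in~\cite{Szymik1}, periodicity only requires~$\pi_2B$ to be an invertible module whose tensor powers are the~$\pi_{2i}B$. A map in~$\cA$ is a cover if it is one on~$\pi_0$. Pushouts along covers exist and commute with~$\pi_0$. We work with sheaves of spaces on~$\cA^{\mathrm{op}}$, in a suitable universe, and write~$\Spf(B)$ for the sheaf represented by~$B$. A classical stack~$\cX$ is regarded as the sheaf $B\mapsto\cX(\pi_0B)$.

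\begin{lemm}\label{lem:lift}
If $\pi_0B\to A$ is relatively perfect, then $\Spf(B)\times_{\Spf(\pi_0B)}\Spf(A)$ is represented by an object of~$\cA$ with $\pi_0=A$.
\end{lemm}

\begin{proof}
By~\cite[Theorem~5.2.5]{Ell2}, the ring~$A/p$ lifts to a $p$-complete and $p$-completely flat $\tau_{\geqslant0}B$-algebra. Its maps to a $p$-complete connective $\tau_{\geqslant0}B$-algebra~$b$ are the algebra maps $A/p\to\pi_0(b)/p$. The same theorem over~$\pi_0B$ identifies its~$\pi_0$ with~$A$, and these maps with the maps $A\to\pi_0b$. Now change base to~$B$.
\end{proof}

Let~$\cB_S^\ori(B)$ be the space of diagrams $(G_j)_{j\in S}$ of oriented $p$-divisible groups over~$B$, in the sense of~\cite{Ell2} and~\cite{Ell3}, which lie in~$\cB_S$ over~$\pi_0B$. An orientation identifies the formal group~$G_j^\circ$ with the formal group~$\Gamma_B$ of~$B$, and its cotangent line with~$\pi_2B$. \'Etale $p$-divisible groups, and maps to them, depend only on~$\pi_0$. Therefore
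\begin{equation}\label{eq:orflag}
\cB_S^\ori=\cB_h^\ori\times_{\cB_h}\cB_S\qquad\text{for }h=\max S.
\end{equation}
Since~$p$ is odd, multiplication of the orientation by~$2$ defines an endomorphism~$\psi$ of~$\cB_S^\ori$ over~$\cB_S$. This is a version of the Adams operations in~\cite{Davies}.

Let~$E_h$ be the Lubin--Tate spectrum of the Honda formal group of height~$h$ over~$\FF_p$. The following form of Lurie's theorem will be needed. It uses the $p$-adic topology on~$\pi_0E_h$.

\begin{lemm}\label{lem:Lurie}
The map $\Spf(\pi_0E_h)\to\cB_h$ is formally \'etale and surjective, and
$\Spf(E_h)=\cB_h^\ori\times_{\cB_h}\Spf(\pi_0E_h)$.
\end{lemm}

\begin{proof}
By~\cite[Section~6]{Ell2}, the spectrum~$E_h$ classifies orientations over the spectral deformation ring~$U$. This is noetherian and connective with $\pi_0U=\pi_0E_h$. Consider the cotangent complex of~$\Spec(U)$ relative to the moduli of spectral $p$-divisible groups. Over the $F$-finite local ring~$\pi_0(U)/p$ it is almost perfect~\cite[Sections~3.2 and~3.3]{Ell2}. It vanishes at the closed point by the universal property of~$U$. By Nakayama's lemma it vanishes wherever~$p$ is nilpotent.

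The moduli functor is cohesive, nilcomplete and compatible with $p$-completion~\cite[Section~3.2]{Ell2}. So a map from~$U$ to a $p$-complete connective ring~$b$ is the same as a map $\pi_0U\to\pi_0b$ with a lift of the induced $p$-divisible group to~$b$. This proves all claims except surjectivity. That holds because a geometric point of~$\cB_h$ is determined by the height of its connected part, and all heights $1,\dots,h$ occur over~$\pi_0(E_h)/p$.
\end{proof}

\subsection{Some linear algebra}

Over a base on which~$2$ is invertible, a {\it pair} $(L,T)$ is a vector bundle with a perfect symmetric form and an isotropic subbundle. Locally it splits as $L=T\oplus\Lambda\oplus T^\vee$, with the quadratic form $2\phi(t)+(\lambda,\lambda)$. The isometries which are the identity on~$T$ are
\[
(t,\lambda,\phi)\longmapsto\bigl(t+a\gamma\lambda+(b-\tfrac12aa^*)\phi,\ \gamma\lambda-a^*\phi,\ \phi\bigr),
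\]
where~$a^*$ is the adjoint of~$a$, and $(a,b,\gamma)$ runs through
\begin{equation}\label{eq:P}
P(T)=\Hom(\Lambda,T)\times\textstyle\bigwedge^2T\times\mathrm O(\Lambda).
\end{equation}
A linear map $u\colon T\to T'$ induces the group homomorphism $P(u)\colon(a,b,\gamma)\mapsto(ua,ubu^\vee,\gamma)$. A {\it relation over~$u$} from $(L,T)$ to~$(L',T')$ is a subbundle of $L\oplus L'$ which in suitable local splittings is
\[
\Delta_u=\{(t,\lambda,u^\vee\phi;\ ut,\lambda,\phi)\}.
\]

\begin{lemm}\label{lem:push}
Given $(L,T)$ and~$u$, there is a pair $(u_*L,T')$ with a relation over~$u$, unique up to unique isomorphism. Composites of relations are relations. If~$u$ maps a subbundle $T_0\subset T$ to a subbundle $T_0'\subset T'$ and induces $T/T_0\cong T'/T_0'$, then a relation over~$u$ is also a relation over $T_0\to T_0'$.
\end{lemm}

\begin{proof}
The formulas show that $(g,P(u)g)$ preserves~$\Delta_u$ for all $g\in P(T)$. If $(1,g')$ preserves~$\Delta_u$, then~$g'$ fixes all $(0,\lambda,\phi)$, so that $g'=1$. For each splitting of~$L$ there is thus exactly one splitting of~$L'$ in which a given relation is~$\Delta_u$. Descent gives the first claim, and $\Delta_v\circ\Delta_u=\Delta_{vu}$ gives the second. For the third, write $T=T_0\oplus C$ and $T'=T_0'\oplus u(C)$ locally, and replace~$\Lambda$ by $C\oplus\Lambda\oplus C^\vee$.
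\end{proof}

\subsection{A first approximation}

For a finite set~$J$ of natural numbers, an upper index~$J$ indicates that~$V$ has been replaced by $V\perp\ZZ_p^J$. It will often be omitted. For $J\subset J'$, adding $\O^{J'\setminus J}$ defines a map $\cK_S^J\to\cK_S^{J'}$.

Fix $(S,n,J)$, and put $k=\ZZ/p^n$ and $h=\max S$. Define a category~$\cC$ as follows. An object~$c$ is a pair $(L,T_h)$ over~$k$ with $T_h^\perp/T_h\cong\Lambda_h/p^n$, together with a flag of direct summands~$T_j$, $j\in S$, such that $T_h/T_j$ has rank~$h-j$. The rank of~$T_h$ is arbitrary. A morphism is a relation over a map of flags which is an isomorphism on the quotients~$T_h/T_j$.

Let~$H(c)$ be the sheaf over~$\cB_S^\ori$ whose sections over $(B,G_\bullet)$ are the maps $\alpha\colon T_\bullet\to G_\bullet(B)$ of diagrams of connective $\ZZ$-modules which identify each $T_h/T_j$ with the \'etale group $(G_h/G_j)[p^n]$. Put
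\[
{}_nQ_S=\colim_{c\in\cC^{\mathrm{op}}}H(c),
\qquad
{}_nY_S={}_n\cK_S\times_{{}_n\cB_S}\cB_S.
\]
Note that $\lim_n{}_nY_S=\cK_S$. By~(G1), a section~$\alpha$ induces a map of flags $T_\bullet\otimes\O\to M(G_\bullet)/p^n$ on $(\pi_0B)^\syn\otimes k$. The pair $\alpha_*(L\otimes\O)$ of Lemma~\ref{lem:push} is a K3 gauge of level~$n$ which contains this flag. This defines a map
\begin{equation}\label{eq:real}
{}_nQ_S\longrightarrow{}_nY_S.
\end{equation}

There are {\it transition maps} which shrink~$S$, lower~$n$ and enlarge~$J$. On~$\cC$ they forget steps of the flag, reduce modulo a smaller power of~$p$, and add an orthogonal summand. The first of these is a functor by the last part of Lemma~\ref{lem:push}. To lower the level of~$\alpha$, one restricts it along $T/p^{n-1}\cong pT\subset T$. These operations are defined in ordinary categories, and the~$H(c)$ depend on them by restriction. Hence the colimits form a coherent diagram indexed by~$(S,n,J)$. The definition of~$H(c)$ does not involve the orientation, so~$\psi$ acts on this diagram. We count~$\psi$ among the transition maps, acting as the identity on~${}_nY_S$. By the uniqueness in Lemma~\ref{lem:push}, the map~\eqref{eq:real} is natural for all of them.

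If~$\Lambda_h$ does not exist, all these sheaves are empty. Otherwise use $\Lambda=\Lambda_h/p^n$ in~\eqref{eq:P}, and extend the functor~$P$ by sifted colimits from finite free $k$-modules to connective $k$-module spectra~$W$. On underlying spaces,
\begin{equation}\label{eq:anim}
P(W)=\colim_{(T,x)}\Map_k(T,W),
\end{equation}
where~$T$ is finite free and $x\in P(T)$. Let~$\cP$ be the sheaf of groups over~$\cB_h^\ori$ associated with $(B,G)\mapsto P(G[p^n](B))$.

\begin{lemm}\label{lem:Q}
The sheaf~${}_nQ_S$ is the pullback of the classifying stack~$\B\cP$ to~$\cB_S^\ori$.
\end{lemm}

\begin{proof}
First let $S=\{h\}$. The functor $W\mapsto\colim_c\Map_k(T_h(c),W)$ preserves sifted colimits. By Lemma~\ref{lem:push}, the functor $c\mapsto T_h(c)$ is a left fibration. So the value on a finite free~$W$ is the fibre over~$W$, which is~$\B P(W)$. The same then holds for all~$W$.

In general we have to show that ${}_nQ_S\to{}_nQ_h$ is an equivalence over~$\cB_S^\ori$, and this is a local question. Let $i=\min S$. Locally $G_\bullet[p^n]=G_i[p^n]\oplus C_\bullet$, where~$C_\bullet$ is a constant flag of free $k$-modules with~$C_i=0$. Both sides are then sheafifications of functors of $W=G_i[p^n](B)$. The first is the colimit over~$c$ of the spaces of maps $T_\bullet(c)\to W\oplus C_\bullet$ which are isomorphisms on the quotients. Each of these spaces is a finite union of copies of $\Map_k(T_h(c),W)$, so the functor preserves sifted colimits. For finite free~$W$ the left fibration $c\mapsto T_\bullet(c)$ identifies it with $\B P(W\oplus C_h)$, which is the second functor.
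\end{proof}

\subsection{The structure group}

Let~$P^\cl$ be the automorphism group of the split object $M(G)\oplus\Lambda_h\oplus M(G)^\vee$ in~${}_nY_h$, relative to~$\cB_h$. By~(G1) it is a finite flat group scheme, with underlying scheme
\begin{equation}\label{eq:Pcl}
P^\cl=\Hom(\Lambda,G[p^n])\times(\textstyle\bigwedge^2G)[p^n]\times\mathrm O(\Lambda).
\end{equation}
The map~\eqref{eq:real} induces a homomorphism $\cP\to P^\cl$. The sheaf~$\cP$ need not be representable, but its affine hull is the desired lift of~$P^\cl$. The reason goes back to Ravenel and Wilson~\cite{RW}: exterior powers of formal groups are realised by Eilenberg--Mac\,Lane spaces.

\begin{prop}\label{prop:hull}
There is a factorisation $\cP\to P^\tp\to P^\cl$ into homomorphisms of sheaves of groups over~$\cB_h^\ori$, with the following properties over every $\Spf(B)\to\cB_h^\ori$ and for all~$m$.

{\upshape(a)} The sheaf~$P^\tp$ is represented by a finite flat $B$-algebra whose~$\pi_0$ is the ring of functions on~$P^\cl$.

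{\upshape(b)} The sheaves~$\cP^m$ and $(P^\tp)^m$ have the same $E_\infty$ ring of functions.

{\upshape(c)} Two functions on the scheme $(P^\cl)^m$ which agree on~$\cP^m$ are equal.
\end{prop}

\begin{proof}
By~\eqref{eq:anim}, the sheaf~$\cP$ is the colimit over $(T,x)$ of the finite flat $B$-schemes $G[T]=\Map(T,G)$. Let~$K$ be the $p$-completed colimit of the $B$-linear duals of their rings of functions. It commutes with base change, and the ring of functions on~$\cP^m$ is the dual of~$K^{\otimes m}$. We will show that~$K$ is finite projective. Then $P^\tp=\Spf(K^\vee)$ is a group which satisfies~(b). By Lemmas~\ref{lem:etale},~\ref{lem:lift} and~\ref{lem:Lurie}, every~$(B,G)$ is locally pulled back from $E=E_h$. By flat descent we may assume~$B=E$.

Here the ring of functions on~$G[T]$ is $E^{\Map_k(T,k[1])}$. The colimit of these spaces is
\[
X=P(k[1])=K(\Lambda^\vee,1)\times K(k,2)\times\mathrm O(\Lambda).
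\]
Indeed,~$\bigwedge^2$ is the antisymmetric summand of the tensor square, and on~$k[1]$ it is all of it. By~\cite[Sections~3.4 and~3.5]{HL}, the $E$-module~$E^X$ is finite free and even. We claim that $K\to(E^X)^\vee$ is an equivalence. As these are $p$-complete $E$-modules, it suffices to check this $K(t)$-locally for $1\leqslant t\leqslant h$.

Put $r=h-t$. There is a $K(t)$-local $E$-algebra~$C_t$, the localisation of a faithfully flat $L_{K(t)}E$-algebra, with a natural equivalence
\[
C_t\otimes_EE^{X'}\simeq C_t^{\Map(\TT^r,X')}
\]
for $\pi$-finite spaces~$X'$ whose homotopy groups are $p$-groups. Here~$\TT^r$ is a torus. This is Lurie's character theorem~\cite{Ell3}, which extends~\cite{Stapleton}; see also~\cite{BenMoshe}. The $K(t)$-local $C_t$-chains on a $\pi$-finite space are dualisable~\cite{HL}. After base change to~$C_t$, the map in question is therefore induced on chains by
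\[
\colim_{(T,x)}\Map(\TT^r,\Map_k(T,k[1]))=P(k[1]\oplus k^r)\longrightarrow\Map(\TT^r,P(k[1])).
\]
This is clearly an equivalence on the first and third factors of~\eqref{eq:P}. On the second it is the cup product
\[
\textstyle\bigwedge^2(k[1]\oplus k^r)=k[2]\oplus k^r[1]\oplus\bigwedge^2k^r\longrightarrow\Map(\TT^r,K(k,2)).
\]
That is an equivalence because $\H^*(\TT^r;k)$ is an exterior algebra. The claim follows, and so does~(b).

We next compare $\Spec(E^0X)$ with~\eqref{eq:Pcl}. Only the factor $D=\Spec E^0K(k,2)$ needs attention. By~\cite[Sections~3.4 and~3.5]{HL}, the cup product identifies the Cartier dual of~$D$ with the scheme of alternating pairings $G[p^n]\times G[p^n]\to\GG_m$. Moreover,~$D$ is the $p^n$-torsion of a $p$-divisible group of height~$\binom h2$ and dimension~$h-1$. The exterior product of sections of~$M(G)/p^n$ therefore induces a homomorphism $D\to(\bigwedge^2G)[p^n]$. After inverting~$p$, both sides are the exterior square of the \'etale group~$G[p^n]$, the second one by~(G1). Since heights and dimensions agree, the two groups have the same discriminant~\cite[Proposition~2]{Tate}. So the homomorphism is an isomorphism. It respects the maps from the~$G[T]$, because on this factor both are the same sums of products of points of~$G[p^n]$. This gives the factorisation and~(a) over~$E$.

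After inverting~$p$, the geometric fibres of~$P^\cl$ are $P(G[p^n])$. Hence finitely many of the classical finite \'etale schemes~$G[T]$ cover~$(P^\cl)^m$. All rings are $p$-torsion free, so~(c) follows. By~(c), the identification in~(a) is unique, so it descends to every~$B$. By~(c) for $m=2$ it is a homomorphism.
\end{proof}

Let~${}_nZ_S$ be the pullback of~$\B P^\tp$ to~$\cB_S^\ori$.

\begin{lemm}\label{lem:Z}
The transition maps extend to the~${}_nZ_S$, and~\eqref{eq:real} factors as a map of coherent diagrams ${}_nQ_S\to{}_nZ_S\to{}_nY_S$.
\end{lemm}

\begin{proof}
Let~$F$ be a sheaf over~$\cB_S^\ori$. A map $\B\cP\to F$ is a section~$x$ of~$F$ with a homomorphism $\cP\to\Aut(x)$. The latter is a map of simplicial objects $\cP^\bullet\to\Aut(x)^\bullet$. Consider the restriction map
\[
\Map({}_nZ_S,F)\longrightarrow\Map({}_nQ_S,F)
\]
over~$\cB_S^\ori$. If the relative diagonal of~$F$ is representable and finite flat, this is an equivalence by Lemma~\ref{lem:Q} and Proposition~\ref{prop:hull}(b). So the arrow ${}_nZ_S\to\cB_S^\ori$ is the reflection of ${}_nQ_S\to\cB_S^\ori$ into the full subcategory of arrows with such a diagonal. Reflections are functorial, which gives the first claim.

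If~$F$ is pulled back from any of the~${}_{n'}Y_{S'}^{J'}$, then $\Aut(x)$ is a classical affine group by~(G3). By Proposition~\ref{prop:hull}(c), the restriction map is an inclusion of components. Such inclusions are stable under limits. Hence a natural transformation $Q\to Y$ extends to~$Z$ as soon as each of its components does. The components extend by Proposition~\ref{prop:hull}.
\end{proof}

\subsection{Representability}

Passing to the limit over~$n$ gives maps $Z_S\to\cK_S$, natural in~$S$ and~$J$, and an endomorphism~$\psi$ of~$Z_S$ over~$\cK_S$.

\begin{defi*}
A {\it realisation} of a chart~$(R,L)$ is an object~$E$ of~$\cA$ with an isomorphism of graded rings $\pi_*E\cong\bigoplus_{i\in\ZZ}\omega^i$, where~$\omega$ has degree~$2$, and with an $E_\infty$ endomorphism~$\psi$ which acts on~$\pi_{2i}E$ as~$2^i$.
\end{defi*}

\begin{prop}\label{prop:rep}
Let~$R$ be a chart with a flag $M(G_\bullet)$ of Brauer subgauges indexed by~$S$. Then $Z_S\times_{\cK_S}\Spf(R)$ is represented by a realisation of~$R$. Its formal group is~$G_j^\circ$, for any $j\in S$.
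\end{prop}

\begin{proof}
By~\eqref{eq:flag} and~\eqref{eq:orflag} we may assume $S=\{h\}$. The sheaves $e=\Spf(E_h)$ and $e^\cl=\Spf(\pi_0E_h)$ map to~$Z_h$ and~$\cK_h$ by means of the split objects. We claim that the pullback of~$e$ along any $\Spf(B)\to Z_h$ is represented by a cover of~$B$, whose~$\pi_0$ represents the pullback of~$e^\cl$.

It suffices to check the corresponding claim for each of the maps $e\to\cB_h^\ori\to Z_h$. For the first it follows from Lemmas~\ref{lem:etale},~\ref{lem:lift} and~\ref{lem:Lurie}. For the second, the pullback is a limit over~$n$ of $P^\tp$-torsors. By Proposition~\ref{prop:hull}(a), each is finite flat over~$B$, and on~$\pi_0$ it is the torsor of splittings of level~$n$. The transition maps of the groups~\eqref{eq:Pcl} are syntomic and surjective, so the limit is a cover.

Thus~$Z_h$ is the colimit of the \v Cech nerve~$e_\bullet$ of~$e$. Its terms are representable, and on~$\pi_0$ it is the \v Cech nerve of $e^\cl\to\cK_h$. The map $\Spf(R)\to\cK_h$ is formally \'etale by Lemma~\ref{lem:etale}(a). By Lemmas~\ref{lem:etale}(b) and~\ref{lem:lift}, the sheaves $e_m\times_{\cK_h}\Spf(R)$ are represented by rings~$B^m$. Moreover,~$\pi_0B^\bullet$ is the Amitsur complex of the $R$-algebra which represents $e^\cl\times_{\cK_h}\Spf(R)$. That algebra is a cover of~$R$ by Lemmas~\ref{lem:split} and~\ref{lem:Lurie}.

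The orientation identifies $\pi_{2i}B^\bullet$ with $\omega^i\otimes_R\pi_0B^\bullet$. So the totalisation~$B$ has homotopy $\bigoplus\omega^i$, and~$B^\bullet$ is the Amitsur complex of the cover $B\to B^0$. Hence~$B$ represents the colimit of the~$\Spf(B^m)$, which is the sheaf in question. Finally,~$\psi$ is a map over~$\Spf(R)$ which doubles the orientation. It therefore acts as~$1$ on~$\pi_0$ and as~$2$ on~$\pi_2$.
\end{proof}

\section{Finite height}

This section removes the choice of a flag, for those charts whose points all have finite height. The rank has to be allowed to vary. A chart for $V\perp\ZZ_p^J$ is said to have {\it type~$J$}. For $J'\subset J$, a {\it morphism} from a chart $(R,L)$ of type~$J$ to a chart $(R',L')$ of type~$J'$ is a ring map $f\colon R\to R'$ with an isometry $f^*L\cong L'\perp\O^{J\setminus J'}$. Morphisms preserve heights by Lemma~\ref{lem:height}(c).

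\subsection{Canonical flags}

Let~$R$ be a chart of finite height. Its strata are affine by Section~\ref{subsec:heights}. Let~$\ell_hR$ be the ring of functions on the formal completion along the stratum of height~$h$. This is again a chart. It is flat over~$R$, and its points have height at most~$h$. For $S=\{h_1<\dots<h_r\}$ put
\[
R_S=\ell_{h_1}\cdots\ell_{h_r}R.
\]
These rings form a cube under~$R$, which is natural for morphisms of charts. Only finitely many are non-zero.

\begin{lemm}\label{lem:flags}
The gauge over~$R_S$ has a flag of Brauer subgauges indexed by~$S$, natural in~$R$ and~$S$.
\end{lemm}

\begin{proof}
Let~$A$ be a chart of finite height, and~$I$ an ideal of definition of~$\ell_hA$. Over $\ell_hA/I^k$, the \'etale map ${}_n\cK_h\to{}_n\cK$ is bijective on geometric points by Lemma~\ref{lem:height}(b). So it is an isomorphism there. In the limit over~$k$ and~$n$, there is a unique Brauer subgauge~$M_h$ of rank~$h$ over~$\ell_hA$.

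Suppose that~$A$ already carries a Brauer subgauge~$M(G)$ of larger rank. The connected part of~$G$ has constant height~$h$ modulo~$I$. So~$G$ has a connected-\'etale sequence over~$\ell_hA$, see~\cite[II.4.9]{Messing}. By uniqueness the connected part gives~$M_h$, and therefore $M_h\subset M(G)$. Induction produces the flag, and uniqueness makes it natural.
\end{proof}

\begin{lemm}\label{lem:cube}
The ring~$R$ is the homotopy limit of the~$R_S$ over all non-empty~$S$.
\end{lemm}

\begin{proof}
The total fibre of the cube is a $p$-complete complex of $R$-modules. Since~$R$ is noetherian, it suffices to show that its derived fibre at every point of $\Spec(R/p)$ vanishes~\cite{Neeman}. Let~$\kappa$ be the residue field of a point of height~$h$. If~$S$ has an element smaller than~$h$, then $R_S\otimes_R\kappa=0$. For all other~$S$, the empty set included, $R_S\otimes_R\kappa\to R_{S\cup\{h\}}\otimes_R\kappa$ is an isomorphism. So all edges of the cube in direction~$h$ become isomorphisms.
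\end{proof}

\subsection{Gluing}

\begin{prop}\label{prop:finite}
There is a functor which assigns to every chart~$R$ of finite height, of any type, a realisation~$E(R)$. Over the rings~$R_S$, its formal group is compatibly identified with that of the canonical flags.
\end{prop}

\begin{proof}
Let~$E_S(R)$ be the realisation of~$R_S$ from Proposition~\ref{prop:rep}. By Lemmas~\ref{lem:Z} and~\ref{lem:flags}, the sheaf which it represents is functorial in~$S$ and in morphisms of charts. Define~$E(R)$ as the limit of the~$E_S(R)$ over all non-empty~$S$. The diagram of groups $\pi_{2i}E_S(R)$ is $\omega^i\otimes_RR_S$. By Lemma~\ref{lem:cube} it has limit~$\omega^i$ and no higher derived limits.
\end{proof}

\section{Infinite height}

This section extends the functor~$E$ to all charts of type~$\emptyset$. As~$V$ is arbitrary, the type is no restriction. All constructions are carried out for $E_\infty$ rings with an endomorphism, so that~$\psi$ is carried along.

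\subsection{Adding variables}

\begin{lemm}\label{lem:stab}
For every chart~$R$ of type~$\emptyset$ there are charts~$R^J$ of type~$J$, with $R^\emptyset=R$, and morphisms $R^J\to R^{J'}$ for $J'\subset J$, functorial in~$R$ and~$J$. The rings $R^{J\setminus j}$ are quotients of~$R^J$ by invertible ideals, and their derived tensor product over~$R^J$, for all $j\in J$, is~$R$.
\end{lemm}

\begin{proof}
Let~$R^J$ be the completion of the symmetric algebra on~$\omega^{\oplus J}$ at its augmentation ideal~$\mathfrak a$. The tangent bundle of~$\cK^J$ at $L\perp\O^J$ is
\[
(\omega^{-1}\otimes\gr_0L)\oplus(\omega^{-1})^{\oplus J}.
\]
Over $R^J/\mathfrak a^2$, modify the constant lift of $L\perp\O^J$ by the tautological element of $(\omega^{-1})^{\oplus J}\otimes\mathfrak a/\mathfrak a^2$. Since~$\cK^J$ is formally smooth, the result lifts to all $R^J/\mathfrak a^k$, and hence to~$R^J$. Modulo~$\mathfrak a$, its Kodaira--Spencer map is the sum of that of~$R$ and the identity of~$\omega^{\oplus J}$. So~$R^J$ is a chart.

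Let $R\to R'$ be a morphism of charts of type~$\emptyset$, and let $J'\subset J$. As~$R^J$ is formally \'etale over~$\cK^J$, the morphism $R^J\to R\to R'$ lifts uniquely to a morphism $R^J\to(R')^{J'}$. This gives the functoriality. On~$\mathfrak a/\mathfrak a^2$, the map $R^J\to R^{J\setminus j}$ is the projection which omits the $j$-th summand. It is therefore surjective, and its kernel is locally generated by an element~$t_j$ lifting a generator of that summand. The~$t_j$ form a regular sequence which generates~$\mathfrak a$.
\end{proof}

\subsection{Extending Postnikov sections}

For a chart~$A$ of any type, define
\[
F_n(A)=\tau_{\geqslant0}\lim_{A\to A'}\tau_{\leqslant2n}\tau_{\geqslant0}E(A'),
\]
where the limit runs over all morphisms to charts~$A'$ of finite height. This is a functor from charts to connective $E_\infty$ rings. If~$A$ has finite height, its value is $\tau_{\leqslant2n}\tau_{\geqslant0}E(A)$.

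\begin{lemm}\label{lem:Hartogs}
If the locus of infinite height has codimension $c\geqslant2n+3$ in $\Spec(A/p)$, then $\pi_*F_n(A)=A\oplus\omega\oplus\dots\oplus\omega^n$.
\end{lemm}

\begin{proof}
Let $U\subset\Spf(A)$ be the locus of finite height. The functor $\tau_{\leqslant2n}\tau_{\geqslant0}E$ is a Zariski sheaf, because its homotopy groups are line bundles. A finite affine cover of~$U$ pulls back to a cover of every~$A'$. So the limit is the spectrum of sections over~$U$. It has a finite filtration with quotients $\mathrm R\Gamma(U,\omega^i)[2i]$ for $0\leqslant i\leqslant n$.

Since~$A/p$ is regular, the local cohomology of~$\omega^i/p^k$ along the complement of~$U$ vanishes in degrees below~$c$. In the limit over~$k$ this gives $\H^0(U,\omega^i)=\omega^i$, and $\H^s(U,\omega^i)=0$ for $0<s<c-1$. The remaining cohomology contributes in degrees at most $2n-c+1\leqslant-2$. It affects neither the groups in degrees~$\geqslant0$ nor their differentials.
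\end{proof}

\subsection{The limit}

\begin{theo}\label{thm:charts}
There is a functor which assigns to every chart~$R$ of type~$\emptyset$ a realisation~$E(R)$, and which agrees with that of Proposition~\ref{prop:finite} on charts of finite height.
\end{theo}

\begin{proof}
Choose finite sets $J_0\subset J_1\subset\cdots$ so large that Lemma~\ref{lem:codim} gives codimension at least~$2n+3$ in rank $N+|J_n|-1$. Define
\[
e_n(R)=\bigotimes_{j\in J_n}F_n(R^{J_n\setminus j}),
\]
where the smash product is taken over~$F_n(R^{J_n})$. Lemma~\ref{lem:Hartogs} applies to all charts in this formula. It shows that $\pi_*F_n(R^{J_n})$ is flat over~$R^{J_n}$, and that the homotopy of the $j$-th factor is its base change to~$R^{J_n\setminus j}$. By the regular sequence in Lemma~\ref{lem:stab}, the K\"unneth spectral sequences collapse. Thus
\[
\pi_*e_n(R)=R\oplus\omega\oplus\dots\oplus\omega^n.
\]

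The ring~$e_n(R)$ is the colimit of the~$F_n(R^J)$ over the poset of subsets $J\subset J_n$ which omit at most one element. Intersection with~$J_n$ maps the poset for~$n+1$ to that for~$n$. The maps $F_{n+1}(R^J)\to F_n(R^{J\cap J_n})$ therefore induce a natural map $e_{n+1}(R)\to e_n(R)$. On homotopy groups it is the projection. Hence $e(R)=\lim_ne_n(R)$ has homotopy $\bigoplus_{i\geqslant0}\omega^i$.

The module~$\omega$ lifts to an invertible $e(R)$-module, whose double suspension maps to~$e(R)$ by an isomorphism on~$\pi_2$. Let~$E(R)$ be the localisation which inverts this map. It is characterised by a universal property~\cite[Proposition~4.3.17]{Ell2}, so it is functorial. Its homotopy is $\bigoplus_{i\in\ZZ}\omega^i$. All these identifications are induced by maps which commute with~$\psi$, so~$\psi$ acts as required.

The morphisms $R^J\to R$ induce natural maps $e_n(R)\to F_n(R)$, compatible in~$n$. If~$R$ has finite height, these are isomorphisms on homotopy groups. This proves the last assertion.
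\end{proof}

\section{The sheaf of K3 spectra}

This section returns to K3 surfaces and assembles the results for the various primes.

\subsection{The statement}

Following~\cite{Szymik1}, a {\it K3 spectrum} consists of an even periodic ring spectrum~$E$, a K3 surface~$X$ over~$\pi_0E$, and an isomorphism $\fBr_X\cong\Gamma_E$. On~$\M_{2d}$, let~$\omega$ be the line bundle of regular $2$-forms. By Serre duality it is the cotangent line of the formal Brauer group.

\begin{theo}\label{thm:main}
For every $d\geqslant1$ there is a sheaf~$\O^\tp$ of $E_\infty$ ring spectra on the \'etale site of the moduli stack~$\M_{2d}$ over~$\ZZ[1/2d]$ with the following property. If $\Spec(R)\to\M_{2d}$ is \'etale and classifies~$X$, then $E=\O^\tp(\Spec R)$ is even periodic, and there are natural isomorphisms
\[
\pi_0E\cong R\qquad\text{and}\qquad\Gamma_E\cong\fBr_X.
\]
\end{theo}

\subsection{The proof}

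It suffices to construct a functor with these properties on those affine \'etale $\Spec(R)\to\M_{2d}$ over which the polarisation is given by a line bundle. These form a covering sieve. The homotopy groups of such a functor are the line bundles~$\omega^i$. It is therefore a sheaf, and its extension to the whole site has the stated values on all affines, by descent.

Let~$p$ be a prime which does not divide~$2d$. In particular~$p$ is odd. The $p$-completion~$R_p$ of~$R$ is a chart by Proposition~\ref{prop:K3}, and Theorem~\ref{thm:charts} provides~$E(R_p)$.

\begin{lemm}\label{lem:Brauer}
The formal group of~$E(R_p)$ is naturally isomorphic to~$\fBr_X$.
\end{lemm}

\begin{proof}
The isomorphisms between these two formal groups form an affine scheme over~$R_p$. Let $\Spf(A)\subset\Spf(R_p)$ be an affine open of finite height. Propositions~\ref{prop:K3} and~\ref{prop:finite} give compatible points of that scheme over the rings~$A_S$. By Lemma~\ref{lem:cube} they come from a unique point over~$A$. These points glue over the locus~$U$ of finite height. Its complement has codimension at least~$9$ by Lemma~\ref{lem:codim}, so that $\H^0(U,\O)=R_p$. The point therefore extends uniquely to~$R_p$.
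\end{proof}

From now on, use this isomorphism to identify $\pi_2E(R_p)$ with $\omega\otimes_RR_p$. Put
\[
\widehat R=\prod_{p\nmid2d}R_p,\qquad\widehat E(R)=\prod_{p\nmid2d}E(R_p).
\]
Then $\pi_{2i}\widehat E(R)=\omega^i\otimes_R\widehat R$. Let~$E_\QQ(R)$ be obtained from the free $E_\infty$ algebra over $R\otimes\QQ$ on $(\omega\otimes\QQ)[2]$ by inverting the generating line. Its homotopy is $\bigoplus_{i\in\ZZ}\omega^i\otimes\QQ$.

The next lemma is where~$\psi$ is used. It is an instance of Sullivan's principle that an endomorphism which lifts a grading automorphism forces formality~\cite{Sullivan}.

\begin{lemm}
There is a natural $E_\infty$ map $E_\QQ(R)\to\widehat E(R)\otimes\QQ$ which induces the evident map on homotopy groups.
\end{lemm}

\begin{proof}
Let $A=\widehat E(R)\otimes\QQ$. The endomorphism~$\psi$ acts on~$\pi_{2i}A$ as~$2^i$. So the equaliser of~$\psi$ and the identity has homotopy only in degrees~$0$ and~$-1$, and its connective cover is the discrete ring~$\pi_0A$. This makes~$A$ a $\pi_0A$-algebra on which~$\psi$ is linear. Similarly, the fibre of $\psi-2$ has homotopy only in degrees~$2$ and~$1$. Its $2$-connective cover gives a $\pi_0A$-linear map $(\pi_2A)[2]\to A$. Both constructions are functorial in~$R$. Restrict them to $R\otimes\QQ$ and $\omega\otimes\QQ$, and apply the universal property of~$E_\QQ(R)$.
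\end{proof}

Now define
\[
\O^\tp(\Spec R)=E_\QQ(R)\times_{\widehat E(R)\otimes\QQ}\widehat E(R).
\]
As~$R$ is flat over~$\ZZ[1/2d]$, the sequence
\[
0\longrightarrow R\longrightarrow(R\otimes\QQ)\oplus\widehat R\longrightarrow\widehat R\otimes\QQ\longrightarrow0
\]
is exact. So the homotopy of this pullback is $\bigoplus\omega^i$.

Over~$\widehat R$, Lemma~\ref{lem:Brauer} identifies its formal group with~$\fBr_X$, by an isomorphism which is the identity on~$\omega$. Over a $\QQ$-algebra there is exactly one such isomorphism. The isomorphisms over $R\otimes\QQ$ and~$\widehat R$ thus agree over $\widehat R\otimes\QQ$, and they glue to a natural isomorphism over~$R$. The proof of Theorem~\ref{thm:main} is complete.

\subsection{Examples}

The local existence results of~\cite{Szymik1} now hold with $E_\infty$ structures, and with no hypothesis on the height.

\begin{prop}
At every geometric point of~$\M_{2d}$, both the \'etale local ring and its completion are the rings~$\pi_0$ of $E_\infty$ K3 spectra for the universal family.
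\end{prop}

\begin{proof}
For the local ring, take the stalk of~$\O^\tp$. In residue characteristic~$p$ the completion is a chart, so Theorem~\ref{thm:charts} applies. Its formal group is identified by Lemma~\ref{lem:Brauer} and base change. In residue characteristic zero, use~$E_\QQ$.
\end{proof}

\begin{exam*}
The Fermat quartic is supersingular in characteristic $p\equiv3$ modulo~$4$. Its deformation ring $W(\overline\FF_p)[\![t_1,\dots,t_{19}]\!]$ is now~$\pi_0$ of an $E_\infty$ K3 spectrum. This spectrum is not Landweber exact: all the~$v_n$ lie in the maximal ideal, and a noetherian local ring has no infinite regular sequence there.
\end{exam*}

\begin{exam*}
The global sections of~$\O^\tp$ form an $E_\infty$ ring spectrum, the counterpart of~$\mathrm{TMF}$ for K3 surfaces of degree~$2d$. It has a descent spectral sequence
\[
\H^s(\M_{2d},\omega^t)\Longrightarrow\pi_{2t-s}\O^\tp(\M_{2d}).
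\]
\end{exam*}

\begin{exam*}
Theorem~\ref{thm:charts} is not confined to rank~$21$. Consider the canonical integral model of a Shimura variety for~$\mathrm{SO}(n,2)$, with $n\geqslant1$ and with hyperspecial level at an odd prime~$p$. Its $p$-completion is formally \'etale over~$\cK$, see~\cite{IKY} and~\cite{MY}. It therefore carries a sheaf of even periodic $E_\infty$ ring spectra which lifts its structure sheaf, on the supersingular locus as well.
\end{exam*}

\end{document}
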